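\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bM}{\mathbb M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\ff}{\mathbf f}
\newcommand{\cneg}{c_{\mathrm{neg}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\avg}{avg}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Negative type, Lipschitz dimension and doubling spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask which finite-dimensional metric spaces carry a bi-Lipschitz equivalent metric of negative type. First, we prove that all spaces of finite Lipschitz dimension do. This is a counterpart, in every dimension, of the Cheeger--Kleiner $L^1$ embedding theorem. It confirms a conjecture of Lee and Sidiropoulos, and it shows that Question 8 of Heinonen and Semmes has a positive answer for targets of negative type. Second, we show that the answer is negative for the target $L^1$, the counterexample being a three-dimensional slit carpet.

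Third, we construct a compact doubling space with no equivalent metric of negative type. Quantitatively, for every fixed $j$ there are uniformly doubling $n$-point spaces that require distortion $\Omega\big(\sqrt{\log n/\log^{(j)}n}\big)$, where $\log^{(j)}$ is the $j$-fold iterated logarithm. The known upper bound is $O(\sqrt{\log n})$.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Question 8 of Heinonen and Semmes \cite{HS} concerns the gap between folding an Ahlfors regular space into Euclidean space, by a regular map, and embedding it there. David and Eriksson-Bique \cite{DEB} showed that the gap is real: Merenkov's slit carpet \cite{Mer} can be folded but not embedded. Recently Eriksson-Bique and Joutsenlahti \cite{EBJ} proved that this carpet does embed into $L^1$. They showed that its Lipschitz dimension is one and applied a theorem of Cheeger and Kleiner \cite{CK13}, which is known to fail in Lipschitz dimension two \cite{LS}. Three questions remain. Is there an embedding theorem that holds in every finite Lipschitz dimension? Does a regular map always lead to an embedding into $L^1$? How much survives if the space is only assumed to be doubling? We settle these questions in terms of metrics of negative type.

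A metric $\rho$ has \emph{negative type} if $\rho(x,y)=\|\Phi(x)-\Phi(y)\|^2$ for some map $\Phi$ into a Hilbert space. We write $\cneg(X)$ for the least distortion of an embedding of $X$ into a metric space of negative type. The metric of $L^1$ has negative type, and the Goemans--Linial relaxation of the sparsest cut problem consists in replacing $L^1$ by this larger class. Khot and Vishnoi \cite{KV} showed that the two classes differ even up to bi-Lipschitz equivalence. So does the Heisenberg group, by the work of Lee and Naor \cite{LN} and Cheeger and Kleiner \cite{CK10a}; the sharp bounds for Heisenberg groups of dimension at least five are due to Naor and Young \cite{NY}.

Every doubling space comes close to having negative type. Indeed, Assouad's theorem \cite{As} provides a map $\Phi$ for which $\|\Phi(x)-\Phi(y)\|^2$ is comparable to $d(x,y)$. What is missing is the triangle inequality for the squared distance, which says that the image of $\Phi$ contains no obtuse angle. Our three results, described below, concern when this can be achieved and what it gives.

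\subsection{Spaces of finite Lipschitz dimension}
A space has finite Lipschitz dimension if it admits a Lipschitz light map into some $\R^N$; see Definition \ref{def:light}. It need not be doubling.

\begin{theorem}\label{thm:positive}
If a metric space $X$ admits a $C$-Lipschitz light map into $\R^N$, then $\cneg(X)\le C_NC^2$, where $C_N$ depends only on $N$. In particular, every metric space with a regular map into a Euclidean space carries an equivalent metric of negative type.
\end{theorem}

Lee and Sidiropoulos \cite{LS} conjectured that their doubling space, which does not embed into $L^1$, has an equivalent metric of negative type. That space has Lipschitz dimension two (see \cite[Section 1.2]{Da}), so the conjecture follows. The theorem also applies to Euclidean buildings, whose Lipschitz dimension is computed in \cite{Da}.

The proof views $X$ as a union of sheets over $\R^N$, which branch over a nested family of balls. On each sheet we place L\'evy's Brownian motion, and where sheets branch we make the copies conditionally independent. This can be done consistently when $N$ is odd, because of the Markov property found by McKean \cite{McK}. Boggio's formula \cite{Bo} for the polyharmonic Green function of a ball then gives the resulting distance explicitly, and the triangle inequality can be read off from it.

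\subsection{$L^1$ embeddability of the slit cube}
Remove from each dyadic subcube of $[0,1]^3$ a central horizontal disc, whose diameter is half the side of the cube, and complete what remains in the path metric. We call the result the \emph{slit cube} $\bM$. Higher-dimensional slit spaces of this kind were studied by Hakobyan \cite{Ha} in connection with quasisymmetric maps.

\begin{theorem}\label{thm:cube}
The slit cube $\bM$ is Ahlfors $3$-regular and admits a regular map into $\R^3$, but it has no bi-Lipschitz embedding into $L^1$.
\end{theorem}

Thus the $L^1$ embedding of \cite{EBJ} does not extend beyond the plane, and $L^1$ cannot replace negative type in the second assertion of Theorem \ref{thm:positive}. Together the two theorems show that the slit cube separates negative type from $L^1$. The proof uses the monotonicity method of \cite{CK10b,LR}. The idea of applying it to two planes glued outside a bounded set comes from \cite{LS}.

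\subsection{Doubling spaces without negative type}
Theorem \ref{thm:positive} and the Lee--Naor theorem cover both classical sources of doubling spaces that do not embed into $L^1$. One might therefore expect all doubling spaces to have equivalent metrics of negative type. To our knowledge this was open. It is false, by nearly the largest possible margin.

\begin{theorem}\label{thm:negative}
There is a compact doubling metric space $X$ with $\cneg(X)=\infty$. Moreover, for every $j\ge2$ there are $K,c>0$ such that, for all large $n$, some $K$-doubling space $X_n$ with at most $n$ points satisfies
\[
\cneg(X_n)\ge c\sqrt{\frac{\log n}{\log^{(j)}n}}.
\]
\end{theorem}

By a theorem of Gupta, Krauthgamer and Lee \cite{GKL}, such spaces embed even into Hilbert space with distortion $O_K(\sqrt{\log n})$. The closest earlier result is due to Lee and Moharrami \cite{LM}. They found metrics whose square roots embed into Hilbert space with bounded distortion but which are far from negative type. Their examples are not doubling and give a smaller power of $\log n$. By Assouad's theorem, Theorem \ref{thm:negative} raises that power to $\frac12-o(1)$.

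As for Laakso graphs \cite{La,LP}, we force the average stretch of an embedding to grow from one scale to the next. A three-dimensional sheet is thickened into a thin slab, the slab is replaced by finitely many tilted sheets, and the process is repeated on each of them. The new ingredient is a Fourier inequality, Lemma \ref{lem:tilt}, which shows that a metric of negative type stretches tilted sheets more than horizontal ones. It plays the role that complex uniform convexity \cite{Gl} plays for $L^1$. A hierarchy of parallel sheets over a Euclidean base appears in the recent counterexample to the Lang--Plaut problem \cite{OAI}; that set lies in Hilbert space and so has negative type.

\section{Notation and definitions}

\noindent Logarithms are in base $2$, and $\log^{(0)}t=t$. A metric space is \emph{$K$-doubling} if each subset of diameter at most $2r$ is a union of $K$ sets of diameter at most $r$. The \emph{aspect ratio} of a finite space is its diameter divided by its least positive distance. A $K$-doubling space of aspect ratio $\Delta$ has at most $K^{1+\log\Delta}$ points.

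\begin{definition}
A pseudometric $\rho$ on $X$ has \emph{negative type} if $\rho(x,y)=\|\Phi(x)-\Phi(y)\|^2$ for some map $\Phi$ from $X$ into a Hilbert space. For a metric space $(X,d)$, we let $\cneg(X)$ be the infimum of those $D$ for which some metric $\rho$ of negative type satisfies $d\le\rho\le Dd$.
\end{definition}

By Schoenberg's criterion, a pseudometric $\rho$ has negative type if and only if $\sum_{i,j}c_ic_j\rho(x_i,x_j)\le0$ for all finite families with $\sum_i c_i=0$. Hence the class is closed under pullbacks, positive multiples, averages and pointwise limits. By Tychonoff's theorem, $\cneg(X)$ is the supremum of $\cneg$ over the finite subsets of $X$.

Two points of a set $U\subset X$ lie in the same \emph{$r$-component} of $U$ if a finite sequence in $U$ with steps of length at most $r$ joins them.

\begin{definition}[\cite{CK13,Da}]\label{def:light}
A $C$-Lipschitz map $\pi:X\to\R^N$ is \emph{$C$-Lipschitz light} if, whenever $\diam W\le r$, all $r$-components of $\pi^{-1}(W)$ have diameter at most $Cr$. A Lipschitz map is \emph{regular} if the preimage of each ball can be covered by a bounded number of balls of the same radius.
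\end{definition}

Regular maps are Lipschitz light \cite[Lemma 8.9]{Da}.

\subsection{Construction of the slit cube}
For a closed dyadic cube $Q\subset[0,1]^3$ with center $c_Q$ and side $\ell(Q)$, the \emph{slit} of $Q$ is the closed horizontal disc with center $c_Q$ and radius $\ell(Q)/4$. Let $d_n$ be the path metric on the complement in $[0,1]^3$ of the slits with $\ell(Q)\ge2^{-n}$. Let $\Omega$ be the set of points of $[0,1]^3$ whose height is not a dyadic rational, and put $d=\sup_nd_n$ on $\Omega$. Then $d(x,y)\ge|x-y|$, with equality for points of equal height.

A slit with $\ell(Q)\le2^{-j}$ lies in the interior of $Q$, and a slit with $\ell(Q)>2^{-j}$ has height in $2^{-j}\Z$. Therefore
\begin{equation}\label{eq:vertical}
\text{a vertical line over a point of $2^{-j}\Z^2$ meets slits only at heights in $2^{-j}\Z$.}
\end{equation}
We may thus join two points of $\Omega\cap Q$ by two horizontal segments and part of a vertical edge of $Q$. This gives
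\begin{equation}\label{eq:cubediam}
\diam_d(\Omega\cap Q)\le4\ell(Q).
\end{equation}
The slit cube $\bM$ is the completion of $(\Omega,d)$. The inclusion of $\Omega$ extends to a $1$-Lipschitz map $\pi:\bM\to\R^3$.

\begin{lemma}\label{lem:cuberegular}
The space $\bM$ is compact and Ahlfors $3$-regular, and $\pi$ is regular.
\end{lemma}

\begin{proof}
Let $\widehat Q$ be the closure of $\Omega\cap Q$ in $\bM$. The sets $\widehat Q$ of any one generation cover $\bM$. They have diameter at most $4\ell(Q)$, and $\pi(\widehat Q)\subset Q$. This gives compactness. It also gives the regularity of $\pi$, because a Euclidean ball of radius $r$ meets boundedly many dyadic cubes of side comparable to $r$.

By \eqref{eq:cubediam}, $d$ induces the Euclidean topology on $\Omega$, so Lebesgue measure on $\Omega$ defines a Borel measure on $\bM$. A ball of radius $r\le1$ in $\bM$ contains some $\widehat Q$ with $\ell(Q)\ge r/10$, and it projects into a Euclidean ball of radius $r$. Its measure is therefore comparable to $r^3$.
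\end{proof}

\section{Embedding spaces of finite Lipschitz dimension}

\noindent In this section we prove Theorem \ref{thm:positive}. After increasing $N$, we may assume that $N=2m-1$ with $m\ge2$.

\subsection*{The distance between two sheets}
Let $\theta$ be a random variable in $[0,1]$ with density proportional to $(1-t^2)^{m-2}$. For an open ball $B=B(c,r)\subset\R^N$, $p\in B$ and $q\in\R^N$, put
\begin{gather*}
h_B(q)=r-\frac{|q-c|^2}{r},\qquad a_B(p,q)=\sqrt{|p-q|^2+h_B(p)h_B(q)},\\
\sigma_B(p,q)=\E\max\{|p-q|,\ \theta a_B(p,q)\}.
\end{gather*}
If $c=0$, then $a_B(0,q)=r$, and expanding the square gives
\begin{equation}\label{eq:inversion}
a_B(p,q)=\Big|\frac{|p|}{r}\,q-\frac{r}{|p|}\,p\Big|\qquad(p\ne0).
\end{equation}
In particular, $a_B$ is well defined. The number $\sigma_B(p,q)$ will be the distance between points over $p$ and $q$ on two sheets that branch over $B$.

\begin{lemma}\label{lem:sigma}
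Let $B=B(c,r)$ and $p\in B$.
\begin{enumerate}
\item The function $\sigma_B(p,\cdot)$ is $1$-Lipschitz on $\R^N$, and $\sigma_B(p,q)=|p-q|$ for $q\notin B$.
\item If $q\in B$, then $(r-|p-c|)\,\E\theta\le\sigma_B(p,q)=\sigma_B(q,p)\le2r$.
\item If $B'\subset B$ is a ball and $p,q\in B'$, then $\sigma_{B'}(p,q)\le\sigma_B(p,q)$.
\item For fixed $p,q$ we have $\sigma_{B(0,R)}(p,q)=R\,\E\theta+o(1)$ as $R\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:inversion}, $a_B(p,\cdot)$ is $1$-Lipschitz, and on $B$ it takes values between $r-|p-c|$ and $2r$. For $q\notin B$ we have $h_B(q)\le0$, so $a_B(p,q)\le|p-q|$. This proves (1) and (2).

For (3), let $B'=B(c',r')\ne B$, so that $r'<r$ and $|c-c'|\le r-r'$. By Cauchy--Schwarz,
\[
\frac{|q-c|^2}{r}\le\frac{|q-c'|^2}{r'}+\frac{|c-c'|^2}{r-r'}\le\frac{|q-c'|^2}{r'}+r-r'.
\]
Thus $0<h_{B'}\le h_B$ on $B'$, which suffices.

For (4), write $\sigma_B=a_B\,\E\theta+\E(|p-q|-\theta a_B)_+$. When $B=B(0,R)$ we have $a_B(p,q)=R+O(1/R)$, and the last expectation tends to zero.
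\end{proof}

We use Boggio's formula \cite{Bo}, in the form given in \cite[Lemma 2.27]{GGS}. For $N=2m-1$ and after scaling, it says that the Green function of $(-\Delta)^m$ on $B$, with Dirichlet boundary conditions, is
\begin{equation}\label{eq:boggio}
k_N\,|p-q|\int_1^{a_B(p,q)/|p-q|}(1-v^{-2})^{m-1}\,dv.
\end{equation}
Here $k_N>0$ depends only on $N$.

Fix a ball $B_0=B(0,R)$. Let $\cH$ be the Sobolev space $H^m_0(B_0)$ with inner product $\kappa\int\nabla^mu\cdot\nabla^mv$, where $\kappa>0$. Since $2m>N$, its elements are continuous, and evaluation at $p$ is represented by a vector $\delta_p\in\cH$ that depends continuously on $p$. For a ball $B\subset B_0$, extension by zero makes $H_0^m(B)$ a closed subspace of $\cH$. Let $P_B$ be the orthogonal projection onto it. Then $P_B\delta_p=0$ for $p\notin B$. Because the inner product is local, disjoint balls give orthogonal subspaces.

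\begin{lemma}\label{lem:green}
For a suitable $\kappa=\kappa(N)$, every ball $B\subset B_0$ and all $p,q\in B$ satisfy
\[
\langle P_B\delta_p,\delta_q\rangle=\sigma_B(p,q)-|p-q|.
\]
\end{lemma}

\begin{proof}
The left side is the reproducing kernel of $H_0^m(B)$, which is $\kappa^{-1}$ times \eqref{eq:boggio}. For $a\ge l>0$ we have
\[
l\int_1^{a/l}(1-v^{-2})^{m-1}dv=2(m-1)\int_0^1(ta-l)_+(1-t^2)^{m-2}dt,
\]
since both sides vanish at $a=l$ and have derivative $(1-l^2/a^2)^{m-1}$ in $a$. The right side is a constant multiple of $\E(\theta a-l)_+=\E\max\{l,\theta a\}-l$. The case $p=q$ follows by continuity.
\end{proof}

\subsection*{Nested families of balls}
Call a family of open balls \emph{laminar} if any two of its members are nested or disjoint. Let $X$ be a finite metric space, let $\pi:X\to\R^N$, and let $\cB$ be a finite laminar family. For $B\in\cB$ of radius $r$, the \emph{sheets over $B$} are the $r$-components of $\pi^{-1}(B)$. If $B'\subset B$, then each sheet over $B'$ is contained in a sheet over $B$. We say that $B$ \emph{separates} $x$ and $y$ if they belong to two different sheets over $B$. Define
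\[
\rho_\cB(x,y)=\max\Big(\{|\pi x-\pi y|\}\cup\{\sigma_B(\pi x,\pi y): B\in\cB\text{ separates $x$ and $y$}\}\Big).
\]

\begin{lemma}\label{lem:laminar}
The function $\rho_\cB$ is a pseudometric of negative type.
\end{lemma}

\begin{proof}
Write $\rho=\rho_\cB$, and let $x,y,w\in X$ have images $p,q,o$. If no ball separates $x$ and $y$, then $\rho(x,y)=|p-q|\le\rho(x,w)+\rho(w,y)$. Suppose that $B$ separates them. If $o\in B$, then $B$ separates $w$ from one of them, say from $x$, and so $\sigma_B(p,o)\le\rho(x,w)$. If $o\notin B$, the same inequality holds by Lemma \ref{lem:sigma}(1). In both cases
\[
\sigma_B(p,q)\le\sigma_B(p,o)+|o-q|\le\rho(x,w)+\rho(w,y).
\]
This proves the triangle inequality.

Next, adjoin to $\cB$ a large ball $B_0=B(0,R)$ containing $\pi(X)$ and all the other balls, and declare $X$ to be the only sheet over it. For each ball $B$ of the enlarged family put $Q_B=P_B-\sum P_{B'}$, where the sum runs over the maximal balls of the family properly contained in $B$. These are disjoint, so $Q_B$ is an orthogonal projection. Moreover,
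\[
\sum_{B'\subset B}Q_{B'}=P_B,\qquad\text{and}\qquad Q_B\delta_p=0\ \text{ for }p\notin B.
\]
Define $\Phi(x)$ in a direct sum of copies of $\cH$, indexed by the pairs $(B,S)$ with $S$ a sheet over $B$. Its $(B,S)$-coordinate is $Q_B\delta_{\pi x}$ if $x\in S$, and zero otherwise.

Then $\langle\Phi(x),\Phi(y)\rangle$ is the sum of $\langle Q_B\delta_p,\delta_q\rangle$ over the balls $B$ that do not separate $x$ and $y$. If no ball separates them, it equals $\langle\delta_p,\delta_q\rangle$. Otherwise, let $B$ be the largest separating ball. The separating balls are exactly the balls $B'\subset B$ that contain $p$ and $q$, so the sum equals $\langle\delta_p,\delta_q\rangle-\langle P_B\delta_p,\delta_q\rangle$. Also $\rho(x,y)=\sigma_B(p,q)$, by Lemma \ref{lem:sigma}(3). In both cases Lemma \ref{lem:green} gives
\[
\langle\Phi(x),\Phi(y)\rangle=\sigma_{B_0}(p,q)-\rho(x,y).
\]
By Lemma \ref{lem:sigma}(4), $\frac12\|\Phi(x)-\Phi(y)\|^2\to\rho(x,y)$ as $R\to\infty$. Hence $\rho$ satisfies Schoenberg's criterion.
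\end{proof}

It remains to average over enough laminar families to see every pair of points.

\begin{proof}[Proof of Theorem \ref{thm:positive}]
We may assume that $X$ is finite. Divide the given map by $C$ and put $\Lambda=C^2$. We obtain a $1$-Lipschitz map $\pi$ such that each sheet over a ball of radius $r$ has diameter at most $2\Lambda r$. If a ball of radius $r$ separates $x$ and $y$, then $r<d(x,y)$. By Lemma \ref{lem:sigma}(2), it follows that $\rho_\cB\le2d$ for every finite laminar family $\cB$.

Let $\omega$ be the volume of the unit ball, let $M=2+4N\omega$, and put $r_k=M^k$. Let $I$ be a finite set of integers such that, for each pair $x\ne y$, some $k\in I$ satisfies
\begin{equation}\label{eq:scale}
2\Lambda r_k<d(x,y)\le2\Lambda Mr_k.
\end{equation}
For $k\in I$, let $\cB_k$ consist of the open balls of radius $r_k$ centered at the points of a uniformly random translate of $2r_k\Z^N$. The translates are chosen independently. Let $\cB$ consist of those balls of $\bigcup_k\cB_k$ that meet $\pi(X)$ and do not meet the boundary of any larger ball of this union. This family is finite and laminar. By Lemma \ref{lem:laminar}, $\rho=\E\rho_\cB$ is a pseudometric of negative type, and $\rho\le2d$.

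Fix $x\ne y$, take $k$ as in \eqref{eq:scale}, and put $p=\pi x$. With probability $\omega4^{-N}$, some $B\in\cB_k$ has its center within $r_k/2$ of $p$. For $l>k$, the ball $B(p,2r_k)$ meets the boundary of a ball of $\cB_l$ with probability at most
\[
\frac{\omega\big((r_l+2r_k)^N-(r_l-2r_k)^N\big)}{(2r_l)^N}\le2N\omega M^{k-l}.
\]
These numbers sum to at most $\frac12$. By independence, with probability at least $\omega4^{-N}/2$ the ball $B$ exists and belongs to $\cB$.

Consider this event. If $\pi y\notin B$, then $\rho_\cB(x,y)\ge r_k/2$. If $\pi y\in B$, then $B$ separates $x$ and $y$ by \eqref{eq:scale}, and Lemma \ref{lem:sigma}(2) gives $\rho_\cB(x,y)\ge r_k\E\theta/2$. Therefore
\[
\rho(x,y)\ge\frac{\omega4^{-N}\,\E\theta}{8M\Lambda}\,d(x,y).\qedhere
\]
\end{proof}

\section{Non-embeddability of the slit cube into $L^1$}

\noindent The horizontal planes just above and just below a slit are close together around the slit and far apart over its middle. We first show that two maps into $L^1$ cannot behave in this way if both are nearly additive along lines. We then find a slit next to which a given Lipschitz map is nearly additive.

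Let $A=\{u\in\R^2:\frac14<|u|<\frac12\}$. Let $u_1,u_2,u_3$ be the vertices of an equilateral triangle inscribed in the circle $|u|=\frac38$. This triangle has perimeter less than $2$, and its interior contains the circle $|p|=\frac18$. Given a finite set $\cT$ of triples $(u,p,v)$ with $p\in[u,v]$, and a map $F$ into $L^1$, put
\[
\delta_\cT(F)=\sum_{(u,p,v)\in\cT}\big(\|F(u)-F(p)\|+\|F(p)-F(v)\|-\|F(u)-F(v)\|\big).
\]

\begin{lemma}\label{lem:pillow}
Let $P$ be a set of $k$ points on the circle $|p|=\frac18$. There are a finite set $U\subset A$ and a finite set $\cT$ of such triples in $B(0,\frac12)$ so that all maps $F^+,F^-:B(0,\frac12)\to L^1$ satisfy
\begin{align*}
\sum_{p\in P}\|F^+(p)-F^-(p)\|\le{}&\sum_{i<j}\|F^+(u_i)-F^+(u_j)\|\\
&+k\Big(\sum_{u\in U}\|F^+(u)-F^-(u)\|+\delta_\cT(F^+)+\delta_\cT(F^-)\Big).
\end{align*}
\end{lemma}

\begin{proof}
Fix distinct $p_1,p_2,p_3\in P$. Call $u,v\in A$ adjacent if the segment $[u,v]$ contains some $p_i$. We claim that this graph has a closed walk of odd length.

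Two points of $A$ on one ray from $p_i$ have a common neighbor on the opposite ray. Given $u\in A$, choose $i\ne j$ so that $u,p_i,p_j$ are not collinear. If $u'$ is near $u$, then the ray from $p_i$ through $u$ and the ray from $p_j$ through $u'$ meet in $A$. So $u$ and $u'$ are joined by a walk of length four. Since $A$ is connected, any two of its points are joined by a walk of even length. Applying this to two adjacent points proves the claim.

For each three-element subset of $P$, choose such a walk. Put its vertices into $U$, and for each of its edges put a corresponding triple $(u,p_i,v)$ into $\cT$. Add $u_1,u_2,u_3$ to $U$. Finally, for each $p\in P$ choose $q\in[u_2,u_3]$ with $p\in[u_1,q]$, and add $(u_2,q,u_3)$ and $(u_1,p,q)$ to $\cT$.

The inequality is linear in the distances, and $|a-b|=\int|\mathbf 1_{a>t}-\mathbf 1_{b>t}|\,dt$ for real $a,b$. So it suffices to treat maps $F^\pm$ with values in $\{0,1\}$. The expression in parentheses is then a nonnegative integer, and we may assume that it is zero. This means that $F^+=F^-$ on $U$, and that $F^\pm(u)=F^\pm(v)$ implies $F^\pm(p)=F^\pm(u)$ for every $(u,p,v)\in\cT$.

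If $F^+$ and $F^-$ differed at three points of $P$, then $F^+$ would change its value along every edge of the corresponding odd walk, which is impossible. So the left side is at most $2$. The first sum on the right equals $2$ unless $F^+(u_1)=F^+(u_2)=F^+(u_3)$. In that case both maps take this common value on all of $P$, and the left side is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cube}]
The first two assertions are in Lemma \ref{lem:cuberegular}. Suppose that $F:\bM\to L^1$ satisfies $d(x,y)\le\|F(x)-F(y)\|\le Dd(x,y)$. Fix $k>16D$, and take $P$, $U$ and $\cT$ from Lemma \ref{lem:pillow}. We regard $\R^2$ as the horizontal plane. For $x\in\Omega_0=\Omega\cap[\frac14,\frac34]^3$ and dyadic $\ell\le\frac14$, put $F_{x,\ell}(u)=F(x+\ell u)$.

Let $e$ be a horizontal unit vector. A Lipschitz curve has a metric derivative almost everywhere. By Fubini's theorem and dominated convergence, there is thus a number $L_e$ with
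\[
\int_{\Omega_0}\|F(x+te)-F(x)\|\,dx=L_et+o(t)\qquad(t\downarrow0).
\]
Translating $\Omega_0$ horizontally by $O(\ell)$ changes this integral by $O(\ell t)$. In each triple of $\cT$ the three segments are parallel, and the length of one is the sum of the other two. Hence the main terms cancel, and
\begin{equation}\label{eq:defect}
\int_{\Omega_0}\delta_\cT(F_{x,\ell})\,dx=o(\ell).
\end{equation}

Fix a power of two $\eta\le\frac1{16}$ so small that the $3\eta$-neighborhood of $U$ lies in $A$. Consider the pairs $x^\pm=c_Q+(y,\pm t)$ in $\Omega_0$, where $\ell(Q)=\ell$, $|y|<\eta\ell$ and $0<t<\eta\ell$. Each of $x^+$ and $x^-$ ranges over a set whose measure is positive and independent of $\ell$. By \eqref{eq:defect}, we can choose a pair for each $\ell$ so that the maps $F^\pm=F_{x^\pm,\ell}$ satisfy $\delta_\cT(F^+)+\delta_\cT(F^-)=o(\ell)$.

For $p\in P$, a path from $x^++\ell p$ to $x^-+\ell p$ must pass around the slit of $Q$. These points are therefore at distance at least $2(\frac18-\eta)\ell\ge\ell/8$.

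For $u\in U$, join $x^++\ell u$ to $x^-+\ell u$ by two horizontal segments and a vertical segment over a nearest point of $\eta\ell\Z^2$. By \eqref{eq:vertical}, the vertical segment can meet a slit only at the height of $c_Q$. At that height it lies in $c_Q+\ell A$, which meets no slit. So these two points are at distance at most $5\eta\ell$.

Lemma \ref{lem:pillow} now yields
\[
k\ell/8\le2D\ell+5k|U|D\eta\ell+o(\ell).
\]
Divide by $\ell$, let $\ell\to0$, and then let $\eta\to0$. We get $k\le16D$, a contradiction.
\end{proof}

\section{Lower bounds for doubling spaces in Theorem \ref{thm:negative}}

\noindent Theorem \ref{thm:negative} will follow from the amplification statement below. Applied to a two-point space $Z$, it already gives the case $j=2$ and the compact example.

\begin{theorem}\label{thm:amplify}
For every $K$ there are $K'$ and $C$ with the following property. Let $Z$ be a finite $K$-doubling space with at least two points and aspect ratio at most $\Delta$, and let $\lambda\ge2$ be a power of two. Then there is a finite $K'$-doubling space $X$, of aspect ratio at most $(\lambda\Delta)^{C\lambda^2}$, such that
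\[
\cneg(X)\ge\frac{\lambda}{5000}\,\cneg(Z).
\]
\end{theorem}

\subsection*{The tilting inequality}
Let $V$ be the product of a standard Gaussian scalar $g$ and an independent standard Gaussian vector in $\R^3$. Put $w(t)=\sqrt{1+t^2}$. Then $\E|V|\le\sqrt3<2$, and
\begin{equation}\label{eq:char}
\E\cos\langle\xi,V\rangle=\E e^{-g^2|\xi|^2/2}=\frac1{w(|\xi|)}.
\end{equation}
We use this law because its characteristic function is superharmonic on $\R^3$. In this section $A$ denotes a uniformly random unit vector in $\R^3$, independent of $V$.

\begin{lemma}\label{lem:tilt}
Let $\Psi$ be a bounded Borel map from $\R^3\times\R$ to a separable Hilbert space, periodic with respect to a lattice of full rank. Put
\[
\psi(v,t)=\avg_{x,u}\|\Psi(x+v,u+t)-\Psi(x,u)\|^2,
\]
the average being taken over a fundamental domain. For $s,\lambda>0$, let $H=\E\psi(sV,0)$ and $T=\E\psi(sV,s\langle A,V\rangle)$. Then
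\[
\psi(0,\lambda s)\le36\lambda^2(T-H)+7T.
\]
\end{lemma}

\begin{proof}
By scaling we may take $s=1$. By Parseval's identity, $\psi$ is a combination of the functions $1-\cos(\langle\xi,v\rangle+\eta t)$ with summable nonnegative coefficients. It suffices to treat one such function.

Put $\alpha=|\xi|$ and $W=\frac12\big(w(\alpha+\eta)+w(\alpha-\eta)\big)$. By \eqref{eq:char}, $H=1-1/w(\alpha)$. Each coordinate of $A$ is uniform on $[-1,1]$, so
\[
1-T=\E\frac1{w(|\xi+\eta A|)}=\frac12\int_{-1}^1\frac{d\tau}{\sqrt{1+\alpha^2+\eta^2+2\alpha\eta\tau}}=\frac1W.
\]
Since $w$ is even and convex, $W\ge\max\{w(\alpha),w(\eta)\}$. In particular $T\ge H\ge0$.

If $\alpha>1$ or $|\eta|>1$, then $7T\ge7(1-2^{-1/2})>2\ge\psi(0,\lambda)$. Otherwise we use $w''\ge5^{-3/2}$ on $[-2,2]$ and $w(\alpha)W\le\sqrt{10}$ to get
\[
T-H=\frac{W-w(\alpha)}{w(\alpha)W}\ge\frac{\eta^2}{2\cdot5^{3/2}\sqrt{10}}\ge\frac{\eta^2}{72}.
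\]
This suffices, because $\psi(0,\lambda)=1-\cos\lambda\eta\le\lambda^2\eta^2/2$.
\end{proof}

\subsection*{Construction of the space}
We need the following theorem of Gupta and Talwar \cite[Theorem 1]{GT}. Every finite $K$-doubling space $(Z,d)$ is contained in a geodesic space $(G,d_G)$, with doubling constant depending only on $K$, such that $d\le d_G\le2d$ on $Z$. From now on $Z$ carries the metric $d_G$, and we put $\Lambda=\cneg(Z,d_G)$. This is at least half of the original value.

Let $m$ be the least power of two with $m\ge\max\{128,4\lambda^2,2\Delta,|Z|\}$. Then $m\le(\lambda\Delta)^{C_1}$ with $C_1=C_1(K)$. Put
\[
\epsilon=m^{-4},\qquad b=m^{16},\qquad n=\lambda^2.
\]
Rescale $G$ so that $\diam Z=1/(8m)$. For each pair $e=\{z,z'\}$ of distinct points of $Z$, let $\ell_e$ be the power of two with $4d_G(z,z')\le\ell_e<8d_G(z,z')$. Then
\begin{equation}\label{eq:period}
\frac1{2m^2}\le\ell_e<\frac1m.
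\end{equation}
By running back and forth along a geodesic, we obtain an $\ell_e$-periodic $1$-Lipschitz curve $\gamma_e:\R\to G$ that equals $z$ on $[0,\ell_e/4]$ and $z'$ on $[\ell_e/2,3\ell_e/4]$.

Let $\T^3=\R^3/\Z^3$, with its flat metric. Let $\cF$ be the set of maps $\T^3\to G$ of the form
\[
f(x)=\gamma_e(\langle a,x\rangle+u),\qquad a\in\ell_e\Z^3,\quad|a|\le1,\quad u\in\epsilon\Z.
\]
These maps are $1$-Lipschitz, and their values lie in a common set of diameter at most $1/m$. Taking $a=0$ gives constant maps, among them every point of $Z$. By \eqref{eq:period}, $|\cF|\le m^2(5m^2)^3m^3\le m^{12}$. We can therefore give the maps $f\in\cF$ distinct labels $\iota(f)\in b^{-1}\Z\cap[0,\epsilon]$.

Write the points of $\T^3\times\cF^n$ as $(x,\ff)$, where $\ff=(f_0,\dots,f_{n-1})$. Define
\begin{gather*}
d\big((x,\ff),(x',\ff')\big)=\max\{|x-x'|,\ t_0,\dots,t_{n-1}\},\\
t_k=b^{-k}\max\big\{d_G\big(f_k(b^kx),f'_k(b^kx')\big),\ |\iota(f_k)-\iota(f'_k)|\big\}.
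\end{gather*}
This is a metric. Its terms satisfy
\begin{equation}\label{eq:terms}
t_k\le b^{-k},\qquad t_k\le|x-x'|\ \text{ if }f_k=f_k',\qquad t_k\ge b^{-k-1}\ \text{ if }f_k\ne f_k'.
\end{equation}
I\-n particular, each \emph{sheet} $\T^3\times\{\ff\}$ is isometric to $\T^3$. Let $X$ be the finite subset on which $x\in b^{-n}\Z^3/\Z^3$.

\begin{lemma}\label{lem:doubling}
The aspect ratio of $X$ is at most $b^n$, and its doubling constant is bounded in terms of $K$ alone.
\end{lemma}

\begin{proof}
By \eqref{eq:terms}, the positive distances in $X$ lie in $[b^{-n},1]$. Let $S\subset X$ have diameter at most $2r$. If $b^{-k-1}>2r$, then $f_k$ is constant on $S$, so $t_k\le|x-x'|$ there. If $b^{-k}\le r$, then $t_k\le r$. At most two values of $k$ remain. For these, $t_k$ is pulled back from a rescaled copy of the doubling space $G\times\R$. Applying the doubling property in these two spaces and in $\T^3$ splits $S$ into boundedly many sets of diameter at most $r$.
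\end{proof}

\subsection*{Growth of the stretch}

\begin{proof}[Proof of Theorem \ref{thm:amplify}]
In view of Lemma \ref{lem:doubling}, only the bound on $\cneg(X)$ remains. Let $\rho$ be a metric of negative type on $X$ with $d\le\rho\le Dd$. Extend it to $\T^3\times\cF^n$ by rounding the first coordinate to the grid. The extension is a pseudometric of negative type, and $\rho\le D(d+2b^{-n})$. For $0\le k\le n$, consider the largest average stretch of a sheet at scale $b^{-k}$:
\[
E_k=\max_{\ff}\ b^k\,\E\int_{\T^3}\rho\big((x,\ff),(x+b^{-k}V,\ff)\big)\,dx.
\]
Then $E_0\ge0$ and $E_n\le4D$. We will prove that
\begin{equation}\label{eq:increment}
\frac{\lambda\Lambda}8\le36\lambda^2(E_{k+1}-E_k)+147D\qquad(0\le k<n).
\end{equation}
Averaging over the $n=\lambda^2$ values of $k$ then gives $\lambda\Lambda/8\le291D$, which implies the theorem.

Fix $k$, and fix a sheet $\ff$ that attains $E_k$. For $x\in\R^3$ and $g\in\cF$, let $[x,g]$ denote the point with first coordinate $b^{-k}x$ on the sheet obtained from $\ff$ by replacing $f_k$ with $g$. Put $\rho_k=b^k\rho$. By \eqref{eq:terms}, and because $2/b\le\epsilon$,
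\begin{equation}\label{eq:upper}
\rho_k([x,g],[x',g'])\le D\big(\max\{|x-x'|,\ d_G(g(x),g'(x'))\}+2\epsilon\big).
\end{equation}
All averages in $x$ below are over $[0,b^k)^3$.

For $z,z'\in Z$, regarded as constant maps, we have $\rho_k([x,z],[x,z'])\ge d_G(z,z')$. Averaging in $x$ gives a metric of negative type on $Z$ that dominates $d_G$. By the definition of $\Lambda$, some pair $e=\{z,z'\}$ therefore satisfies
\begin{equation}\label{eq:pair}
\avg_x\rho_k([x,z],[x,z'])\ge\Lambda d_G(z,z')\ge\Lambda\ell_e/8.
\end{equation}
Write $\gamma=\gamma_e$ and $\ell=\ell_e$, and put $s=\ell/(2\lambda)$. By \eqref{eq:period}, $s\ge m^{-3}$. Hence $\epsilon\le s/m$, and both $1/s$ and $sb$ are integers.

For $u\in\R$, let $\bar u=\epsilon\lfloor u/\epsilon\rfloor$, and let $c_u\in\cF$ be the constant map with value $\gamma(\bar u)$. Define
\[
\psi(v,t)=\avg_{x,u}\rho_k([x,c_u],[x+v,c_{u+t}]),
\]
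where $u$ ranges over $[0,\ell)$. Since $\rho_k$ has negative type, Lemma \ref{lem:tilt} applies to $\psi$. We estimate its three terms in turn.

\smallskip
\emph{The vertical term.} For half of all values of $u$ we have $\{c_u,c_{u+\ell/2}\}=\{z,z'\}$. Thus \eqref{eq:pair} gives
\begin{equation}\label{eq:vert}
\psi(0,\lambda s)=\psi(0,\ell/2)\ge\Lambda\ell/16=s\lambda\Lambda/8.
\end{equation}

\emph{The horizontal term.} The triangle inequality for $\rho_k$, applied to $1/s$ consecutive steps, gives $s\,\psi(v,0)\le\psi(sv,0)$. By \eqref{eq:upper}, the points $[x,c_u]$ and $[x,f_k]$ are at $\rho_k$-distance at most $2D/m$. Since $\ff$ attains $E_k$, we obtain
\begin{equation}\label{eq:hor}
H\ge s\,\E\psi(V,0)\ge s(E_k-4D/m).
\end{equation}

\emph{The tilted term.} Fix the unit vector $A$. Rounding its coordinates toward zero gives $a\in\ell\Z^3$ with $|a|\le1$ and $|a-A|\le2/m$. The maps $g_u(x)=\gamma(\langle a,x\rangle+\bar u)$ belong to $\cF$. Substituting $u+\langle a,x\rangle$ for $u$, we have
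\[
\psi(v,\langle A,v\rangle)=\avg_{x,u}\rho_k\big([x,c_{u+\langle a,x\rangle}],\ [x+v,c_{u+\langle a,x\rangle+\langle A,v\rangle}]\big).
\]
By \eqref{eq:upper}, the first point here is within $3D\epsilon$ of $[x,g_u]$, and the second is within $D(3\epsilon+2|v|/m)$ of $[x+v,g_u]$. For each $u$, the triangle inequality applied to $sb$ consecutive steps gives
\[
\E\avg_x\rho_k([x,g_u],[x+sV,g_u])\le sb\ \E\avg_x\rho_k([x,g_u],[x+V/b,g_u])\le sE_{k+1}.
\]
Take $v=sV$, use $\epsilon\le s/m$ and $\E|V|\le2$, and average over $A$. We get
\begin{equation}\label{eq:tilted}
T\le s(E_{k+1}+10D/m).
\end{equation}
Directly from \eqref{eq:upper} we also have $T\le D(2s+3\epsilon)\le3Ds$.

\smallskip
Insert these estimates into Lemma \ref{lem:tilt} and divide by $s$:
\[
\frac{\lambda\Lambda}8\le36\lambda^2\Big(E_{k+1}-E_k+\frac{14D}m\Big)+21D.
\]
Since $m\ge4\lambda^2$, this implies \eqref{eq:increment}.
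\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:negative}]
Apply Theorem \ref{thm:amplify} to a two-point space, with $\lambda=2^i$. This gives finite spaces $Y_i$ with a common doubling constant $K$ and with $\cneg(Y_i)\to\infty$. Rescale $Y_i$ to have diameter $4^{-i}$, and let $Y_\infty$ be a single point. On the disjoint union of these spaces, let points of $Y_i$ and $Y_{i'}$ with $i<i'\le\infty$ be at distance $4^{-i}$. The resulting space $X$ is compact and $(K+1)$-doubling, and $\cneg(X)=\infty$.

For the quantitative statement, we prove the following by induction on $j\ge0$. There are $K_j,c_j>0$ such that, for all large real $N$, some finite $K_j$-doubling space of aspect ratio at most $2^N$ satisfies
\[
\cneg\ge c_j\sqrt{N/\log^{(j)}N}.
\]
For $j=0$, a two-point space works. Assume the claim for $j$, and apply it with $\log N$ in place of $N$. We get a space $Z$ of aspect ratio at most $N$ with $\cneg(Z)\ge c_j\sqrt{\log N/\log^{(j+1)}N}$. Let $C$ be the constant of Theorem \ref{thm:amplify} for $K_j$, and let $\lambda$ be the largest power of two with $2C\lambda^2\log N\le N$. For large $N$ we have $2\le\lambda\le N$, and so $(\lambda N)^{C\lambda^2}\le2^N$. Since $\lambda$ is comparable to $\sqrt{N/\log N}$, Theorem \ref{thm:amplify} gives the claim for $j+1$.

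The space obtained for given $j$ and $N$ has at most $K_j^{1+N}$ points. Choosing $N=\log n/\log K_j-1$ proves the theorem with $j+1$ in place of $j$.
\end{proof}

\begin{remark}
Each step of the induction increases the doubling constant. We do not know whether the order $\sqrt{\log n}$ is attained with a fixed doubling constant, as it is for embeddings into $L^1$ by \cite{NY}. We have also not tried to find the least Assouad dimension of a space with $\cneg(X)=\infty$.
\end{remark}

\end{document}
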